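# The stochastic six-vertex model is a marking of every Macdonald process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin, Bufetov and Wheeler proved that the height function of the stochastic six-vertex model along a down-right path is distributed as the lengths of the partitions in a Hall–Littlewood process, the case $q=0$ of a Macdonald process. We extend this to every $q\in(0,1)$. An explicit Markov chain, depending only on $q$ and $t$, marks some rows of the partitions. The numbers of marked rows have exactly the joint law of the height function, and the number of unmarked rows has uniformly exponential tails. At $q=t$ this represents the multi-point law of the six-vertex model through the determinantal Schur process. As a consequence, ASEP and TASEP with step initial data can be coupled at matching times so that their height profiles are ordered and differ by $O(1)$ at each site.

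## 1. Introduction

### 1.1. The models

Fix $t\in(0,1)$ and positive numbers $a_i,b_j$ with $a_ib_j<1$ for all $i,j\ge1$.

Consider the stochastic six-vertex model in the quadrant, with a path entering each row from the left and none entering from below. Let $H(i,j)$ be the number of paths leaving $[1,i]\times[1,j]$ through its top side. In the notation of [BBW], $H(i,j)=j-h(i+1,j)$. The function $H$ vanishes on the axes and is sampled recursively. With $w=a_ib_j$ and $k=H(i-1,j-1)$:

* if $H(i-1,j)\ne H(i,j-1)$, then $H(i,j)=k+1$;
* if both equal $k$, then $H(i,j)=k$ with probability $\frac{1-w}{1-tw}$, and otherwise $H(i,j)=k+1$;
* if both equal $k+1$, then $H(i,j)=k+2$ with probability $\frac{t(1-w)}{1-tw}$, and otherwise $H(i,j)=k+1$.

Let $\Gamma=(v_0,\dots,v_L)$ be a down-right lattice path from the vertical axis to the horizontal axis. For $q\in[0,1)$, the *Macdonald process along $\Gamma$* [BC] is a probability measure on sequences of partitions $\varnothing=\lambda^0,\lambda^1,\dots,\lambda^L=\varnothing$. The weight of a sequence has a factor

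$$P_{\lambda^s/\lambda^{s-1}}(a_i;q,t)\ \text{ for a step }(i-1,j)\to(i,j),\qquad Q_{\lambda^{s-1}/\lambda^{s}}(b_j;q,t)\ \text{ for a step }(i,j)\to(i,j-1).$$

The normalizing constant is a finite product of factors $\Pi(a_ib_j)$, where

$$\Pi(w)=\frac{(tw;q)_\infty}{(w;q)_\infty}=\sum_{p\ge0}\frac{(t;q)_p}{(q;q)_p}\,w^p .$$

This is the Hall–Littlewood process for $q=0$ and the Schur process for $q=t$. We write $\ell(\lambda)$ for the number of nonzero rows of $\lambda$.

### 1.2. Previous results

**Many points, $q=0$.** The main theorem of Borodin, Bufetov and Wheeler [BBW, Theorem 4.3] says that for $q=0$ the vectors $(\ell(\lambda^s))_s$ and $(H(v_s))_s$ have the same law. Bufetov and Matveev [BM] realized this by one random field on the whole quadrant. There are spin [BP, BMP], half-space [BBCW] and coloured [BW, AB] versions; see also the survey [Pe]. None of these concerns Macdonald processes with general $(q,t)$.

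**One point, all $q$.** Borodin [Bo, Corollary 4.4] proved that if $v_s=(i,j)$ and $\lambda=\lambda^s$, then

$$\mathbb E\prod_{r=0}^{j-H(i,j)-1}(1+yt^r)=\mathbb E\prod_{r=1}^{j}\bigl(1+y\,q^{\lambda_r}t^{j-r}\bigr).\tag{1.1}$$

The case $q=t$, and its ASEP limit [BO], link the one-point law to determinantal processes. Borodin asked in [Bo, §1] whether a many-point extension exists, noting that the one available requires $q=0$.

**Many points, asymptotically.** For fixed $t$, convergence of the homogeneous six-vertex model and of ASEP to the Airy sheet was proved by Aggarwal, Corwin and Hegde [ACH], after a two-point result of Dimitrov [Di].

To my knowledge, no exact many-point relation between $H$ and the Macdonald process above was known for any $q>0$.

### 1.3. New results

A *marked partition* is a pair $\xi=(\lambda,\mu)$ of partitions such that $\lambda/\mu$ is a vertical strip. The rows of $\lambda$ that meet the strip are *marked*. Their number is $k(\xi)=|\lambda|-|\mu|$.

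For a partition $\lambda$, define a probability law $K_\lambda$ on $\{0,\dots,\ell(\lambda)\}$ as follows. Start a counter at $0$ and read the rows of $\lambda$ from shortest to longest. When the counter is $k$, a row of length $d$ leaves it unchanged with probability $q^dt^k$, and otherwise increases it by one. Then $K_\lambda$ is the law of the final value.

Let $\chi$ be a random variable with

$$\mathbb P(\chi=r)=(q;t)_\infty\,\frac{q^r}{(t;t)_r},\qquad r\ge0 .$$

In (4.4) we define stochastic kernels $p^\uparrow$ and $p^\downarrow$ by explicit product formulas that involve only $q$ and $t$. They update $\mu$ when a horizontal strip is added to, or removed from, $\lambda$.

The *marked Macdonald process along $\Gamma$* is sampled in two stages. First sample the Macdonald process $(\lambda^s)$. Then, starting from $\mu^0=\varnothing$, sample $\mu^1,\mu^2,\dots$ in order, using $p^\uparrow$ on right steps and $p^\downarrow$ on down steps. Put $\xi^s=(\lambda^s,\mu^s)$.

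**Theorem 1.** *Let $q,t\in(0,1)$.*

**(a)** *For every down-right path $\Gamma$,*
$$\bigl(k(\xi^s)\bigr)_{0\le s\le L}\ \overset{d}{=}\ \bigl(H(v_s)\bigr)_{0\le s\le L}.$$

**(b)** *Conditionally on the entire sequence $(\lambda^0,\dots,\lambda^L)$, the variable $k(\xi^s)$ has law $K_{\lambda^s}$. Under this conditioning, $\ell(\lambda^s)-k(\xi^s)$ is nonnegative and stochastically dominated by $\chi$.*

**(c)** *There is a random field of marked partitions $(\xi(i,j))_{i,j\ge0}$ whose restriction to every down-right path is the marked Macdonald process, and for which the whole field $(k(\xi(i,j)))_{i,j\ge 0}$ has the law of $H$.*

As $q\to0$, all rows become marked and we recover the theorem of [BBW]. The one-point marginal gives (1.1). Both deductions are in §6.

At $q=t$, the Macdonald process is determinantal [OR], and its lengths are distributed as the height function $H^\circ$ of the model with $t=0$ and the same $a_i,b_j$. This gives a comparison that is uniform in the size of the system and in all the $a_i,b_j$.

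**Corollary 2.** *For every down-right path $\Gamma$ there is a coupling in which $H\le H^\circ$ on $\Gamma$ and*
$$\mathbb P\bigl(H^\circ(v)-H(v)\ge r\ \big|\ H^\circ|_\Gamma\bigr)\le \frac{t^r}{1-t}\qquad(v\in\Gamma,\ r\ge1).$$
*In particular, for $u_1,\dots,u_m\in\Gamma$, integers $h_1,\dots,h_m$, and an integer $r\ge0$,*
$$\Bigl(1-\frac{m\,t^{r+1}}{1-t}\Bigr)\,\mathbb P\bigl(H^\circ(u_l)\ge h_l+r\ \forall l\bigr)\le \mathbb P\bigl(H(u_l)\ge h_l\ \forall l\bigr)\le \mathbb P\bigl(H^\circ(u_l)\ge h_l\ \forall l\bigr).$$

Consider ASEP with right rate $1$ and left rate $t$, started with exactly the sites $x\le0$ occupied. Let $N_T(x)$ be the number of particles to the right of $x$ at time $T$. Let $N^\circ_T(x)$ be the same quantity for TASEP, which is the case $t=0$.

**Corollary 3.** *For each $T>0$ there is a coupling of $N_T(\cdot)$ and $N^\circ_{(1-t)T}(\cdot)$ such that, for all $x\in\mathbb Z$ and $r\ge1$,*
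$$N_T(x)\ge N^\circ_{(1-t)T}(x)\quad\text{a.s.},\qquad \mathbb P\bigl(N_T(x)-N^\circ_{(1-t)T}(x)\ge r\bigr)\le\frac{t^r}{1-t}.$$
*Moreover, let $t=t(T)$ satisfy $(1-t)^4T/\log^3T\to\infty$, and put $\theta=(1-t)T$ and $x=\lfloor 2^{1/3}\theta^{2/3}u\rfloor$. Then*
$$2^{4/3}\theta^{-1/3}\bigl(\theta/4-x/2-N_T(x)\bigr)\ \Longrightarrow\ \mathcal A_2(u)-u^2$$
*locally uniformly in $u$, where $\mathcal A_2$ is the Airy$_2$ process.*

The exponent $4$ is optimal, since the KPZ equation appears when $(1-t)^4T$ is of order one [ACQ].

### 1.4. Method

As in [BBW], we use operators whose exchange relations contain the six-vertex weights. We replace their $t$-boson operators by difference operators in two sets of variables. Commuting operators of this kind are known from the shuffle algebra of the cyclic quiver [FT, Ne, Ts], and I claim no novelty for the identities of §2. They are proved here directly, by a residue induction in the style of Ruijsenaars [Ru].

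The new ingredient is that these operators act on marked partitions with nonnegative entries and project onto the Macdonald transfer matrices (§§3–4). The field is then built by the bijectivization method of [BP, BMP].

Throughout, $0<q,t<1$ and $\tau=1/t$.

## 2. Commuting difference operators

Let $V=X\sqcup Z$ be a finite set of independent variables of two types. The *charge* of $R\subset V$ is $c(R)=|R\cap X|-|R\cap Z|$. For distinct $u,v\in V$, put

$$f(u,v)=\begin{cases}u-v,&u\in X,\ v\in Z,\\ u-qv,&u\in Z,\ v\in X,\\ (u-v)^{-1},&u,v\text{ of the same type},\end{cases}\qquad\qquad W_R=\prod_{u\in R,\ v\in V\setminus R}f(u,v).$$

The function $f(u,v)$ is homogeneous of degree $-c(u)c(v)$. Hence $W_R$ is homogeneous of degree $-c(R)\,c(V\setminus R)$.

We will use that a rational function which is symmetric in $u,u'$, and has at most a simple pole along $u=u'$, has no pole there. The first lemma is an interpolation identity of Sylvester type.

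**Lemma 4.** *If $|X|=|Z|$ and $I\subset X$, then*
$$\sum_{J\subset Z,\ |J|=|I|}W_{I\cup J}=M_I,\qquad\text{where}\quad M_I:=\prod_{x\in I,\ x'\in X\setminus I}\frac{x-qx'}{x-x'} .$$

*Proof.* The sum is symmetric in the $Z$-variables, so it is a polynomial in them. Each term stays bounded when one $z$ tends to infinity, so the sum does not depend on $Z$. Specialize $Z$ to $I\cup q(X\setminus I)$. Only the term in which $J$ takes the values $I$ survives, and it equals $M_I$. ∎

Let $\varphi(u,v)=f(u,v)f(v,\tau u)$, and define

$$S_d(V)=\sum_{\substack{R\subset V:\ c(R)=c(V\setminus R)\\ |R\cap X|=d}}\ \ \prod_{u\in R,\ v\in V\setminus R}\varphi(u,v).$$

**Lemma 5.** *For all $d$, we have $S_d(V)=S_{|X|-d}(V)$.*

*Proof.* We use induction on $|V|$; the case $V=\varnothing$ is trivial. We may assume $c(V)=2\delta$ with $\delta\in\mathbb Z$, since otherwise both sums are empty. Let $\Delta=S_d(V)-S_{|X|-d}(V)$.

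By symmetry, $\Delta$ has no pole along $u=u'$. Its only other possible poles are simple ones along $u'=\tau u$, with $u,u'$ of the same type. Only terms with $u\in R$ and $u'\notin R$ contribute to such a residue. For any third variable $v$, homogeneity gives

$$\varphi(v,\tau u)=f(v,\tau u)f(\tau u,\tau v)=\tau^{-c(u)c(v)}\varphi(u,v).$$

So at $u'=\tau u$, the factors that join $\{u,u'\}$ to the other variables multiply to

$$\tau^{-c(u)(\delta-c(u))}\prod_{v\ne u,u'}\varphi(u,v),$$

which depends on neither $R$ nor $d$. The residue of $\Delta$ is therefore a multiple of a difference of the same form for $V\setminus\{u,u'\}$. It vanishes by induction. Hence $\Delta$ is a polynomial.

As $u\to\infty$, every term is $O(u^{-2c(u)\delta})$. If $\delta\neq0$, choose $u$ with $c(u)\delta>0$ to conclude that $\Delta=0$.

If $\delta=0$, then $\Delta$ is constant, and we evaluate it at $z_i=x_i$ for all $i$. Only sets $R$ that are unions of pairs $\{x_i,z_i\}$ survive, and $S_d$ becomes

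$$\sum_{|I|=d}\ \prod_{i\in I,\ j\notin I}\frac{(x_i-qx_j)(x_j-q\tau x_i)}{(x_i-x_j)(x_j-\tau x_i)} .$$

When all ratios $x_{i+1}/x_i$ tend to $0$, each factor tends to $q$. The sum tends to $\binom{|X|}{d}q^{d(|X|-d)}$, which is invariant under $d\mapsto|X|-d$. So $\Delta=0$. ∎

Let $\sigma_R$ be the operator on rational functions that multiplies each variable in $R$ by $\tau$. Put

$$\mathcal T^\delta_d=\sum_{c(R)=\delta,\ |R\cap X|=d}W_R\,\sigma_R .$$

**Lemma 6.** *For fixed $\delta$, the operators $\mathcal T_d^\delta$ commute.*

*Proof.* We have $\mathcal T^\delta_d\mathcal T^\delta_e=\sum W_R\,\sigma_R(W_{R'})\,\sigma_R\sigma_{R'}$. Fix the total shift; that is, fix $V_2=R\cap R'$ and $V_1=R\,\triangle\,R'$. Let $V_0$ be the set of remaining variables, and let $R_1=R\setminus R'$. Then

$$c(R_1)=c(V_1\setminus R_1)=\delta-c(V_2).$$

In $W_R\,\sigma_R(W_{R'})$, the factors involving $V_0$ do not depend on $R_1$. The factors joining $V_2$ to $V_1$ multiply to

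$$\tau^{-c(V_2)c(R_1)}\prod_{u\in V_2,\ v\in V_1}f(u,v),$$

which does not depend on $R_1$ either. The remaining factors give $\prod_{u\in R_1,\,v\in V_1\setminus R_1}\varphi(u,v)$.

The coefficient of the shift is thus a common factor times $S_{d-|V_2\cap X|}(V_1)$. By Lemma 5, it is unchanged when $d$ and $e$ are swapped. ∎

From now on $X=\{x_1,\dots,x_n\}$ and $Z=\{z_1,\dots,z_{n-1}\}$, so that $c(V)=1$. Call $R$ *admissible* if $c(R)\in\{0,1\}$. In that case $V\setminus R$ is also admissible, and $W_R$ has degree $0$. Define

$$A_d=q^{\binom d2}\mathcal T_d^0,\qquad B_d=q^{\binom d2}\mathcal T^1_d,\qquad A(a)=\sum_d a^dA_d,\qquad B(a)=\sum_d a^dB_d .$$

**Proposition 7.** *We have $[A(a),A(a')]=[B(a),B(a')]=0$. With $w=a/a'$,*

$$\begin{aligned}(1-tw)\,A(a)B(a')&=(1-w)\,B(a')A(a)+(1-t)\,A(a')B(a),\\ (1-tw)\,B(a)A(a')&=(1-t)w\,B(a')A(a)+t(1-w)\,A(a')B(a).\end{aligned}$$

*Moreover, for every $I\subset X$,*

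$$\sum_{R\text{ admissible},\ R\cap X=I}W_R=M_I.\tag{2.1}$$

*Proof.* The commutativity is Lemma 6.

Adjoin a variable $z_0$ to $Z$ and let $z_0\to\infty$. For $R\subset V$ of charge $0$, the enlarged weight of $R$ tends to $W_R$. For $R\subset V$ of charge $1$, the enlarged weight of $R\cup\{z_0\}$ tends to $W_R$. So Lemma 4 gives (2.1). Now apply Lemma 6 with $\delta=0$, and take the terms in which $z_0$ is shifted exactly once. This shows that

$$A_dB_e+B_dA_e\quad\text{is symmetric in }d,e.\tag{2.2}$$

Next adjoin instead a variable $x_0$ to $X$, and take $\delta=1$. As $x_0\to\infty$, the enlarged operator $\mathcal T^1_{d+1}$ has leading term

$$x_0^{-1}\bigl(\mathcal T^0_d\,\sigma_{x_0}-q^d\,\mathcal T^1_{d+1}\bigr).$$

In the product of two such operators, take the terms in which $x_0$ is shifted exactly once. Since $\sigma_{x_0}x_0^{-1}=t\,x_0^{-1}\sigma_{x_0}$, we find that $tq^e\,\mathcal T_d^0\mathcal T^1_{e+1}+q^d\,\mathcal T^1_{d+1}\mathcal T^0_e$ is symmetric in $d,e$. Multiplying by $q^{\binom d2+\binom e2}$ shows that

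$$tA_dB_{e+1}+B_{d+1}A_e\quad\text{is symmetric in }d,e.\tag{2.3}$$

Since $B_0=0$, the generating functions of (2.2) and (2.3) are

$$\begin{aligned}A(a)B(a')+B(a)A(a')&=A(a')B(a)+B(a')A(a),\\ tw\,A(a)B(a')+B(a)A(a')&=t\,A(a')B(a)+w\,B(a')A(a).\end{aligned}$$

Solving these two equations gives the stated relations. ∎

## 3. Positive matrices

Let $\Omega_n$ be the set of integer sequences $\nu=(\nu_1\ge\dots\ge\nu_{2n-1})$. Identify the positions $1,\dots,2n-1$ with the variables $x_1,z_1,x_2,\dots,z_{n-1},x_n$. At $\nu\in\Omega_n$, evaluate the variables by

$$x_i=q^{i-1}\tau^{\nu_{2i-1}},\qquad z_i=q^{i}\tau^{\nu_{2i}}.$$

Then

$$x_i>qx_i\ge z_i\ge x_{i+1}>0,\tag{3.1}$$

and $\sigma_R$ corresponds to $\nu\mapsto\nu+\mathbf 1_R$.

**Lemma 8.** *Let $\nu\in\Omega_n$ and let $R$ be admissible. Then $W_R(\nu)>0$ if $\nu+\mathbf 1_R\in\Omega_n$, and $W_R(\nu)=0$ otherwise.*

*Proof.* By (3.1), each $f(u,v)$ is finite. It is positive if $u$ precedes $v$, and nonpositive if $v$ precedes $u$. It is zero exactly when $v$ immediately precedes $u$ and the two corresponding entries of $\nu$ are equal. Hence $W_R(\nu)=0$ exactly when $\nu+\mathbf 1_R\notin\Omega_n$.

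Otherwise, the number of negative factors is the sum of the positions in $R$ minus $|R|(|R|+1)/2$. Let $d=|R\cap X|$. The sum of the positions has the parity of $d$. So does $|R|(|R|+1)/2$, because $|R|\in\{2d-1,2d\}$. Thus the number of negative factors is even. ∎

Write $\nu\prec\tilde\nu$ if both lie in $\Omega_n$ and $\tilde\nu=\nu+\mathbf 1_R$ with $R$ admissible. With $d=|R\cap X|$, define the positive numbers

$$U_n(\nu,\tilde\nu)=q^{\binom d2}\,W_R(\nu),\qquad D_n(\tilde\nu,\nu)=q^{\binom d2-d(n-1)}\,W_{V\setminus R}(\tilde\nu).$$

For $\varepsilon\in\{0,1\}$, define matrices $U_n^\varepsilon(a)$ and $D_n^\varepsilon(b)$ indexed by $\Omega_n$. Their entries are $a^dU_n(\nu,\tilde\nu)$ and $b^dD_n(\tilde\nu,\nu)$ when $\nu\prec\tilde\nu$ with $c(R)=\varepsilon$, and zero otherwise.

**Lemma 9.** *With $w=ab$, the matrices $U^\varepsilon=U_n^\varepsilon(a)$ and $D^\varepsilon=D_n^\varepsilon(b)$ satisfy*

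$$\begin{aligned}U^0D^1&=D^1U^0,\qquad\qquad U^1D^0=D^0U^1,\\ U^0D^0&=\frac{1-w}{1-tw}\,D^0U^0+\frac{1-t}{1-tw}\,D^1U^1,\\ U^1D^1&=\frac{(1-t)w}{1-tw}\,D^0U^0+\frac{t(1-w)}{1-tw}\,D^1U^1 .\end{aligned}\tag{3.2}$$

*Proof.* The entries are continuous in $(q,t)$, so we may assume that $q$ and $t$ are multiplicatively independent. Then no denominator of any $W_R$ vanishes at a point of $\mathbb Z^{2n-1}$. We may therefore evaluate the coefficients in Proposition 7 at $\nu\in\Omega_n$. By Lemma 8, the terms passing through a point outside $\Omega_n$ vanish. So Proposition 7 holds with the matrices $U_n^0,U_n^1$ in place of $A,B$.

Let $E$ be the matrix of the translation $\nu\mapsto\nu-\mathbf 1_V$. It commutes with $U_n^\varepsilon$, because the $W_R$ have degree $0$. Since $\binom d2-d(n-1)=\binom{n-d}2-\binom n2$, we have

$$D_n^\varepsilon(b)=q^{-\binom n2}\,b^n\,U_n^{1-\varepsilon}(1/b)\,E .$$

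Now take $a'=1/b$ in Proposition 7. ∎

## 4. Marked partitions

The map
$$(\lambda,\mu)\mapsto\nu=(\lambda'_1,\mu'_1,\lambda'_2,\mu'_2,\dots)$$
identifies marked partitions with nonincreasing integer sequences that are eventually zero. If $\lambda_1<n$, we regard $(\lambda,\mu)$ as an element of $\Omega_n$.

The relation $\xi\prec\tilde\xi$ then says that $\tilde\lambda/\lambda$ and $\tilde\mu/\mu$ are horizontal strips and that $k(\tilde\xi)-k(\xi)\in\{0,1\}$. This last difference equals $c(R)$, and $d=|\tilde\lambda|-|\lambda|$.

### 4.1. The limit $n\to\infty$

The trailing zeros of $\nu$ give *pairs* $(z_i,x_{i+1})$ with common value $q^i$. Let $(z,x)$ be any pair with common value $y$, and let $x'\in X$ and $z'\in Z$ be other variables. Then

$$\begin{aligned}f(x',z)f(x',x)&=1,& f(z',z)f(z',x)&=\frac{z'-qy}{z'-y},\\ f(z,z')f(x,z')&=1,& f(z,x')f(x,x')&=q\,\frac{x'-y/q}{x'-y}.\end{aligned}\tag{4.1}$$

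Hence, for $\xi\prec\tilde\xi$ and $n$ large,

$$\frac{U_{n+1}(\xi,\tilde\xi)}{U_n(\xi,\tilde\xi)}=\prod_{z\in R\cap Z}\frac{z-q^{n+1}}{z-q^n},\qquad \frac{D_{n+1}(\tilde\xi,\xi)}{D_n(\tilde\xi,\xi)}=\prod_{x\in R\cap X}\frac{x-q^{n-1}}{x-q^n},$$

with the variables evaluated at $\xi$ and at $\tilde\xi$ respectively. Both ratios are $1+O(q^n)$. So the limits $U=\lim U_n$ and $D=\lim D_n$ exist and are positive.

Define matrices $U^\varepsilon(a)$ and $D^\varepsilon(b)$ on marked partitions as before, and put

$$U(a)=U^0(a)+U^1(a),\qquad D(b)=D^0(b)+D^1(b).$$

**Proposition 10.** *For $a,b>0$ with $ab<1$, the matrices $U^\varepsilon(a)$ and $D^\varepsilon(b)$ satisfy (3.2) with every right-hand side multiplied by $\Pi(ab)$.*

*Proof.* Fix marked partitions $\xi,\xi'$ whose rows are all shorter than $m$. Fix also a monomial $a^eb^d$. We take its coefficient in the $(\xi,\xi')$ entry of (3.2) and let $n\to\infty$.

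On the left, the intermediate states range over a fixed finite set of marked partitions. So the left side converges term by term.

On the right, an intermediate state $\eta\in\Omega_n$ satisfies $\eta\prec\xi$ and $\eta\prec\xi'$, and it may have entries equal to $-1$. These form a final segment of length $2p+\gamma\le 2d$, where $\gamma\in\{0,1\}$. Replacing them by zeros gives a marked partition $\eta^\circ$. The triple $(\eta^\circ,p,\gamma)$ ranges over a finite set independent of $n$, so we treat each triple separately. Call the variables $x_1,z_1,\dots,x_m$ the *front*.

*Step 1: removing the last $p$ pairs.* Let $n'=n-p$, and let $\eta^\flat\in\Omega_{n'}$ be $\eta$ without its last $2p$ entries. This deletion changes no charges. The deleted pairs have values $q^i$ at $\xi$ and $tq^i$ at $\eta$, for $n'\le i<n$. By (4.1),

$$\frac{D_n(\xi,\eta)}{D_{n'}(\xi,\eta^\flat)}=q^{-pn'-\binom p2}\prod_z\frac{z-q^n}{z-q^{n'}} .$$

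The product runs over the $z$-coordinates of $\xi$ that are not lowered. These are some fixed front coordinates, together with $q^m,\dots,q^{n'-1}$. So the product tends to

$$\prod_{s\ge1}\frac{1-q^{s+p}}{1-q^s}=\frac1{(q;q)_p}.$$

Similarly,

$$\frac{U_n(\eta,\xi')}{U_{n'}(\eta^\flat,\xi')}=q^{p(e-p)+\binom p2}\prod_x\Bigl(q^p\,\frac{x-tq^{n'-1}}{x-tq^{n-1}}\Bigr)=q^{pn'+\binom p2}\prod_x\frac{x-tq^{n'-1}}{x-tq^{n-1}} .$$

Here $x$ runs over the $n'-(e-p)$ $x$-coordinates of $\eta$ that are not raised. These are some fixed front coordinates, together with $q^m,\dots,q^{n'-1-\gamma}$. The last product tends to $(tq^\gamma;q)_p$. Therefore

$$D_n(\xi,\eta)\,U_n(\eta,\xi')=\Bigl(\frac{(tq^\gamma;q)_p}{(q;q)_p}+o(1)\Bigr)\,D_{n'}(\xi,\eta^\flat)\,U_{n'}(\eta^\flat,\xi').\tag{4.2}$$

*Step 2: the terms with $\gamma=1$ tend to zero.* By (4.2) we may assume $p=0$. Then $x_n$ is the only variable outside the front that moves. Call the pairs $(z_i,x_{i+1})$ with $m\le i\le n-2$ the *middle*.

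First consider $D_n(\xi,\eta)$. It equals $q^{\binom d2-d(n-1)}$ times the product of $f(u,v)$ over $u$ not lowered and $v$ lowered. We split this product according to $u$.

* The factors with $u$ in the front are bounded.
* By (4.1), the factors with $u$ in the middle give $q^{n-1-m}\frac{x-q^{m-1}}{x-q^{n-2}}$ for each lowered $x$. This is $O(q^n)$ for each of the $d-1$ lowered $x$ in the front, and $O(1)$ for $x_n=q^{n-1}$.
* For $u=z_{n-1}$ we get bounded factors, and the factor $f(z_{n-1},x_n)=(1-q)q^{n-1}$.

The product is thus $O(q^{dn})$, and $D_n(\xi,\eta)=O(1)$.

Next consider $U_n(\eta,\xi')$, where $u$ is raised and $v$ is not. By (4.1), the factors with $u$ in the front have a bounded product. For $u=x_n=tq^{n-1}$, the front gives bounded factors, the middle gives $1$, and $f(x_n,z_{n-1})=(t-1)q^{n-1}$. So $U_n(\eta,\xi')=O(q^n)$, which completes this step.

*Step 3: summation.* For $\gamma=0$, the expression (4.2) converges to

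$$\frac{(t;q)_p}{(q;q)_p}\,D(\xi,\eta^\circ)\,U(\eta^\circ,\xi').$$

The $p$ pairs contribute $(ab)^p$ to the monomial, so the sum over $p$ produces $\Pi(ab)$. This proves the relations as identities of power series in $a,b$.

Each entry of $D^\varepsilon U^{\varepsilon'}$ is a polynomial. Hence all the series converge for $ab<1$, and the relations hold numerically. ∎

### 4.2. Projection onto Macdonald polynomials

Let
$$G(\lambda)=P_{\lambda'}(1,q,q^2,\dots;t,q)\in(0,\infty).$$
Note that the two Macdonald parameters are swapped here.

**Proposition 11.** *Let $\lambda,\tilde\lambda$ be partitions and $d=|\tilde\lambda|-|\lambda|$. Write $\xi=(\lambda,\mu)$ and $\tilde\xi=(\tilde\lambda,\tilde\mu)$. For every marking $\mu$ in the first identity, and every marking $\tilde\mu$ in the second,*

$$\sum_{\tilde\mu}a^d\,U(\xi,\tilde\xi)=\frac{G(\tilde\lambda)}{G(\lambda)}\,P_{\tilde\lambda/\lambda}(a),\qquad \sum_{\mu}b^d\,D(\tilde\xi,\xi)=\frac{G(\lambda)}{G(\tilde\lambda)}\,Q_{\tilde\lambda/\lambda}(b).\tag{4.3}$$

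*Proof.* Both sides vanish unless $\tilde\lambda/\lambda$ is a horizontal strip. Let $I$ be the set of its columns. By (2.1) and Lemma 8,

$$\sum_{\tilde\mu}U_n(\xi,\tilde\xi)=q^{\binom d2}M_I(\xi),\qquad \sum_\mu D_n(\tilde\xi,\xi)=q^{\binom d2-d(n-1)}M_{X\setminus I}(\tilde\xi).$$

The right sides do not involve the markings. So the sums in (4.3) define matrices $\bar U(a)$ and $\bar D(b)$ indexed by ordinary partitions.

We use the Pieri rule in the following form [Ma, Ch. VI, §6]. In $n$ variables, let $\hat P_\kappa=P_\kappa(\,\cdot\,;t,q)/P_\kappa(1,q,\dots,q^{n-1};t,q)$. Then

$$e_d\,\hat P_\kappa=\sum_{|I|=d}q^{\binom d2}\prod_{i\in I,\,j\notin I}\frac{qy_i-y_j}{y_i-y_j}\ \hat P_{\kappa+\mathbf 1_I},\qquad y_i=t^{\kappa_i}q^{n-i}.$$

For $\kappa=\lambda'$ we have $y_i=q^{n-1}/x_i$, so the coefficient is $q^{\binom d2}M_I$. By Macdonald duality [Ma, Ch. VI, §§5–7], the coefficient of $P_{\tilde\lambda'}(\,\cdot\,;t,q)$ in $e_dP_{\lambda'}(\,\cdot\,;t,q)$ is $P_{\tilde\lambda/\lambda}(1;q,t)$. Letting $n\to\infty$ gives the first identity.

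For the second, add the four relations of Proposition 10 and sum over the final marking. This gives

$$\bar U(a)\bar D(b)=\Pi(ab)\,\bar D(b)\bar U(a).$$

Let a matrix $C$ act on symmetric functions in variables $Y$ by
$$Q_\lambda/G(\lambda)\ \mapsto\ \sum_\kappa C(\lambda,\kappa)\,Q_\kappa/G(\kappa).$$
By the first identity and the Pieri rule for the $Q_\lambda$, the matrix $\bar U(a)$ acts as multiplication by $g(a)=\prod_{y\in Y}\Pi(ay)$. So the operator $\mathcal L$ given by $\bar D(b)$ satisfies

$$\mathcal L1=1,\qquad \mathcal L\bigl(g(a)\phi\bigr)=\Pi(ab)\,g(a)\,\mathcal L\phi .$$

The coefficients of $g(a)$ generate the algebra of symmetric functions, so these conditions determine $\mathcal L$. The map $\phi(Y)\mapsto\phi(Y,b)$ satisfies them, and so it equals $\mathcal L$. The branching rule $Q_{\tilde\lambda}(Y,b)=\sum_\lambda Q_{\tilde\lambda/\lambda}(b)Q_\lambda(Y)$ gives the second identity. ∎

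We can now define the kernels of Theorem 1. For $\xi\prec\tilde\xi=\xi+\mathbf 1_R$ and $I=R\cap X$, put

$$p^\uparrow(\tilde\mu\mid\xi,\tilde\lambda)=\lim_{n\to\infty}\frac{W_R(\xi)}{M_I(\xi)},\qquad p^\downarrow(\mu\mid\tilde\xi,\lambda)=\lim_{n\to\infty}\frac{W_{V\setminus R}(\tilde\xi)}{M_{X\setminus I}(\tilde\xi)}.\tag{4.4}$$

Both are set to zero if $\xi\not\prec\tilde\xi$. They are the summands in (4.3) divided by their sums. Hence they are probability distributions whenever $\tilde\lambda/\lambda$ is a horizontal strip.

### 4.3. Reversibility

**Lemma 12.** *There is a positive function $F$ on marked partitions such that*
$$F(\xi)\,U(\xi,\tilde\xi)=F(\tilde\xi)\,D(\tilde\xi,\xi)\qquad\text{whenever }\xi\prec\tilde\xi .$$

*Proof.* Fix $n$. Take positions $\alpha<\beta$ and an integer $g\ge0$. Let $u,v$ be the values of the corresponding variables when $\nu_\alpha-\nu_\beta=g$, and set

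$$\rho_{\alpha\beta}(g)=\tau^{-c(u)c(v)/2}\left|\frac{f(u,v)}{f(v,\tau u)}\right|.\tag{4.5}$$

By homogeneity this is well defined. By the proof of Lemma 8, it is finite and positive. Put

$$\Phi(\nu)=\prod_{\alpha<\beta}\ \prod_{g=0}^{\nu_\alpha-\nu_\beta-1}\rho_{\alpha\beta}(g).$$

Now pass from $\nu$ to $\tilde\nu=\nu+\mathbf 1_R$, and let $u,v$ be the values at $\nu$ in positions $\alpha<\beta$. If only $\alpha$ is raised, these two positions multiply $\Phi$ by (4.5). If only $\beta$ is raised, they multiply $\Phi$ by

$$\tau^{c(u)c(v)/2}\left|\frac{f(\tau v,\tau u)}{f(u,\tau v)}\right|=\tau^{-c(u)c(v)/2}\left|\frac{f(v,u)}{f(u,\tau v)}\right| .$$

The total power of $\tau$ is $-c(R)\,c(V\setminus R)/2=0$. Therefore

$$\Phi(\tilde\nu)/\Phi(\nu)=W_R(\nu)/W_{V\setminus R}(\tilde\nu).$$

It follows that $F_n(\xi)=q^{(n-1)|\lambda|}\Phi(\xi)$ satisfies the required identity for $U_n$ and $D_n$. Also $F_n(\varnothing)=1$.

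Every $\xi$ is the end of a chain $\varnothing\prec\dots\prec\xi$, because lowering all nonzero entries of $\nu$ by one is an admissible move. So $F_n(\xi)$ is a fixed finite product of ratios $U_n/D_n$. It converges to a positive limit $F(\xi)$. ∎

## 5. Proof of Theorem 1

By (4.3) and (4.4), the marked Macdonald process gives a sequence $\varnothing=\xi^0,\dots,\xi^L=\varnothing$ a probability proportional to

$$\prod_{\text{right steps}}U(a_i)(\xi^{s-1},\xi^s)\ \prod_{\text{down steps}}D(b_j)(\xi^{s-1},\xi^s).\tag{5.1}$$

The factors $G$ cancel along the path.

### Proof of (c) and (a)

Let $\mathsf p_w(h\mid k,k_1,k_2)$ be the probability, under the rule of §1.1, that $H(i,j)=h$ given $H(i-1,j-1)=k$, $H(i-1,j)=k_1$ and $H(i,j-1)=k_2$.

The matrix $U^\varepsilon$ raises $k$ by $\varepsilon$, and $D^\varepsilon$ lowers it by $\varepsilon$. Comparing (3.2) with §1.1, we see that Proposition 10 says exactly the following: for all $\xi,\xi',h$,

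$$\sum_{\zeta:\ k(\zeta)=h}U(a)(\xi,\zeta)\,D(b)(\zeta,\xi')=\Pi(ab)\sum_\eta D(b)(\xi,\eta)\,U(a)(\eta,\xi')\ \mathsf p_{ab}\bigl(h\mid k(\eta),k(\xi),k(\xi')\bigr).\tag{5.2}$$

We build the field recursively, with empty marked partitions on both axes. Suppose that

$$\eta=\xi(i-1,j-1),\qquad \xi=\xi(i-1,j),\qquad \xi'=\xi(i,j-1)$$

are already defined, with $\eta\prec\xi$ and $\eta\prec\xi'$. Using fresh randomness:

1. Sample $h$ from $\mathsf p_{a_ib_j}(\,\cdot\mid k(\eta),k(\xi),k(\xi'))$.
2. Sample $\xi(i,j)=\zeta$ among the marked partitions with $k(\zeta)=h$, with probability proportional to $U(a_i)(\xi,\zeta)\,D(b_j)(\zeta,\xi')$.

By (5.2), the normalizing sum in step 2 is finite and positive. Also $\xi\prec\zeta$ and $\xi'\prec\zeta$, so the recursion can continue. By step 1, the field $k(\xi(i,j))$ obeys the six-vertex rule, and so it has the law of $H$.

It remains to show that the law along any $\Gamma$ is proportional to (5.1). We use induction on the number of unit squares under $\Gamma$. If $\Gamma$ runs along the axes, both laws are concentrated on the sequence of empty partitions.

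Suppose the claim holds for a path containing
$$(i-1,j)\to(i-1,j-1)\to(i,j-1),$$
and replace the middle point by $(i,j)$. The values on the old path do not depend on the randomness used at $(i,j)$. So the law on the new path is obtained by multiplying (5.1) by the probabilities in steps 1 and 2 and summing over $\eta$. By (5.2), this replaces the two factors involving $\eta$ by

$$\Pi(a_ib_j)^{-1}\,U(a_i)(\xi,\zeta)\,D(b_j)(\zeta,\xi').$$

This is (5.1) for the new path, up to a constant. This proves (c), and (a) follows.

### Proof of (b)

Run the marking chain along any fixed sequence $\varnothing=\lambda^0,\dots,\lambda^s$ of additions and removals of horizontal strips. Later partitions have no effect on $\mu^s$. The probability that $\mu^s=\mu$ is proportional to the sum, over $\mu^1,\dots,\mu^{s-1}$, of the product of the corresponding weights $U$ and $D$.

By Lemma 12, this product is $F(\lambda^s,\mu)/F(\varnothing)$ times the product of the weights of the reversed sequence. By (4.3), the sum of the reversed weights does not depend on $\mu$. So the law of $\mu^s$ is proportional to $F(\lambda^s,\cdot)$. In particular, it depends only on $\lambda^s$.

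We may therefore compute this law along a convenient sequence. We build $\lambda^s$ one row at a time, from the shortest row to the longest.

A typical step goes from $\xi=(\lambda,\mu)$ to $\tilde\lambda=(d,\lambda_1,\lambda_2,\dots)$, where $d\ge\lambda_1$. Here $I=\{x_1,\dots,x_d\}$. Since $\tilde\mu\subset\tilde\lambda$, we have $R\subset\{x_1,z_1,\dots,x_d,z_d\}$. So $k$ is unchanged exactly when $R$ is this whole set, and otherwise $k$ increases by one.

When $R$ is the whole set, its complement consists of $x_{d+1}=q^d$ and of pairs with values $q^{d+1},\dots,q^{n-1}$. By (4.1) and telescoping,

$$W_R(\xi)=\prod_{i=1}^d\frac{z_i-q^n}{x_i-q^d},\qquad M_I(\xi)=\prod_{i=1}^d\frac{x_i-q^n}{x_i-q^d}.$$

By (4.4), the probability that $k$ is unchanged is therefore

$$\prod_{i=1}^d\frac{z_i}{x_i}=q^d\,t^{|\lambda|-|\mu|}=q^d\,t^{k(\xi)} .$$

This is the rule that defines $K_{\lambda^s}$.

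Finally, while the counter equals $k$, each row leaves it unchanged with probability at most $qt^k$. So $\ell(\lambda^s)-k(\xi^s)$ is dominated by $\sum_{k\ge0}\chi_k$, where the $\chi_k$ are independent and $\mathbb P(\chi_k\ge r)=(qt^k)^r$. This sum has generating function $(q;t)_\infty/(qy;t)_\infty$. By Euler's identity, it has the law of $\chi$. ∎

## 6. Consequences

### The theorem of Borodin, Bufetov and Wheeler

Let $q\to0$. The weights and the normalizing constant of the Macdonald process converge to those of the Hall–Littlewood process, so the laws converge in total variation. Also $\mathbb P(\chi=0)=(q;t)_\infty\to1$. The law of $H$ does not depend on $q$. So (a) and (b) give $(\ell(\lambda^s))_s\overset d=(H(v_s))_s$ at $q=0$.

### Borodin's identity

Pad $\lambda$ with zeros so that it has $j$ rows; this does not change $K_\lambda$. Suppose $r$ rows have been read, the counter is $k$, and the next row has length $d$. Then

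$$1+yq^dt^r=(1-q^dt^k)+q^dt^k\,(1+yt^{r-k}).$$

Induction on $r$ gives

$$\prod_{r=1}^j\bigl(1+yq^{\lambda_r}t^{j-r}\bigr)=\sum_kK_\lambda(k)\prod_{r=0}^{j-k-1}(1+yt^r).$$

Taking expectations and using (a) and (b) gives (1.1).

### Randomization is necessary for $q>0$

At the point $(1,1)$ we have $\lambda=(d)$ for some $d\geq 0$. With $w=a_1b_1$,
$$\mathbb P(H(1,1)=0)=\frac{1-w}{1-tw}=\frac{\Pi(qw)}{\Pi(w)}.$$
Compare coefficients of $w^d$ after multiplying by $\Pi(w)$. Any rule that produces $H(1,1)$ from $\lambda$ without using $a_1,b_1$ must output $0$ with probability exactly $q^d$. So no such rule is deterministic.

### Proof of Corollary 2

Take $q=t$. The Schur process does not depend on this common value. Letting $q=t\to0$ in Theorem 1 shows that $(\ell(\lambda^s))_s$ has the law of $H^\circ|_\Gamma$.

For the given $t$, the pair $(k(\xi^s),\ell(\lambda^s))_s$ is then a coupling of $H|_\Gamma$ and $H^\circ|_\Gamma$ with $H\le H^\circ$. Since $\sum_{i<r}t^i/(t;t)_i=1/(t;t)_{r-1}$, we have

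$$\mathbb P(\chi\ge r)=1-(t^r;t)_\infty\le\frac{t^r}{1-t}.$$

Part (b) gives the conditional tail bound. The two-sided inequality follows from $H\le H^\circ$ and a conditional union bound. ∎

### Proof of Corollary 3

We use the following consequence of [Ag, Theorem 3]. Fix $\mathsf L,\mathsf R\ge0$. Consider the homogeneous six-vertex model in which a lone vertical path goes straight with probability $\epsilon\mathsf L$, and a lone horizontal path goes straight with probability $\epsilon\mathsf R$. Put $n=\lfloor T/\epsilon\rfloor$. As $\epsilon\to0$, the process $x\mapsto n-H(n+x,n)$ converges in finite-dimensional distributions to the particle counts at time $T$ of step ASEP with left rate $\mathsf L$ and right rate $\mathsf R$.

Take all $a_ib_j=1-(1-t)\epsilon$. For $H^\circ$, the two probabilities are $0$ and $(1-t)\epsilon$. So $n-H^\circ(n+\cdot\,,n)$ converges to $N^\circ_{(1-t)T}$.

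For $H$, they are $t\epsilon'$ and $\epsilon'$, where $\epsilon'=\epsilon/(1+t\epsilon)$. We have $0\le\lfloor T/\epsilon'\rfloor-n\le T+1$. By §1.1, also
$$\mathbb P\bigl(H(i+1,j+1)\ne H(i,j)+1\bigr)\le\epsilon .$$
So replacing $\lfloor T/\epsilon'\rfloor$ by $n$ does not affect the limit, and $n-H(n+\cdot\,,n)$ converges to $N_T$.

Apply Corollary 2 to the path $(0,n)\to(2n,n)\to(2n,0)$. The resulting couplings are tight in the product topology, because their marginals converge. Any subsequential limit has the two stated properties.

For the last assertion, a union bound shows that, with probability tending to one,

$$\max_{|x|\le T}\bigl(N_T(x)-N^\circ_{\theta}(x)\bigr)\le\frac{3\log T}{1-t}.$$

Under the hypothesis, the right side is $o(\theta^{1/3})$, and $\theta\to\infty$. The stated limit is known for $N^\circ_\theta$ in place of $N_T$; see [Jo], or the totally asymmetric case of [ACH, Theorem 1.1] for this normalization. Hence it holds for $N_T$. ∎

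## References

[Ag] A. Aggarwal, *Convergence of the stochastic six-vertex model to the ASEP*, arXiv:1607.08683.

[AB] A. Aggarwal, A. Borodin, *Colored line ensembles for stochastic vertex models*, arXiv:2402.06868.

[ACH] A. Aggarwal, I. Corwin, M. Hegde, *Scaling limit of the colored ASEP and stochastic six-vertex models*, arXiv:2403.01341.

[ACQ] G. Amir, I. Corwin, J. Quastel, *Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions*, Comm. Pure Appl. Math. 64 (2011).

[BBCW] G. Barraquand, A. Borodin, I. Corwin, M. Wheeler, *Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process*, Duke Math. J. 167 (2018).

[Bo] A. Borodin, *Stochastic higher spin six vertex model and Macdonald measures*, arXiv:1608.01553.

[BBW] A. Borodin, A. Bufetov, M. Wheeler, *Between the stochastic six vertex model and Hall–Littlewood processes*, arXiv:1611.09486.

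[BC] A. Borodin, I. Corwin, *Macdonald processes*, arXiv:1111.4408.

[BO] A. Borodin, G. Olshanski, *The ASEP and determinantal point processes*, Comm. Math. Phys. 353 (2017).

[BW] A. Borodin, M. Wheeler, *Coloured stochastic vertex models and their spectral theory*, arXiv:1808.01866.

[BM] A. Bufetov, K. Matveev, *Hall–Littlewood RSK field*, arXiv:1705.07169.

[BMP] A. Bufetov, M. Mucciconi, L. Petrov, *Yang–Baxter random fields and stochastic vertex models*, arXiv:1905.06815.

[BP] A. Bufetov, L. Petrov, *Yang–Baxter field for spin Hall–Littlewood symmetric functions*, arXiv:1712.04584.

[Di] E. Dimitrov, *Two-point convergence of the stochastic six-vertex model to the Airy process*, Comm. Math. Phys. 398 (2023).

[FT] B. Feigin, A. Tsymbaliuk, *Bethe subalgebras of $U_q(\widehat{\mathfrak{gl}}_n)$ via shuffle algebras*, arXiv:1504.01696.

[Jo] K. Johansson, *Discrete polynuclear growth and determinantal processes*, Comm. Math. Phys. 242 (2003).

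[Ma] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford University Press, 1995.

[Ne] A. Neguț, *Quantum toroidal and shuffle algebras*, Adv. Math. 372 (2020).

[OR] A. Okounkov, N. Reshetikhin, *Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram*, J. Amer. Math. Soc. 16 (2003).

[Pe] L. Petrov, *From Yang–Baxter to Robinson–Schensted–Knuth*, arXiv:2609.18502.

[Ru] S. N. M. Ruijsenaars, *Complete integrability of relativistic Calogero–Moser systems and elliptic function identities*, Comm. Math. Phys. 110 (1987).

[Ts] A. Tsymbaliuk, *Difference operators via GKLO-type homomorphisms: shuffle approach and application to quantum Q-systems*, arXiv:2207.02804.
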